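\documentclass[10pt]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear]{natbib}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\renewcommand{\P}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ve}{\mathbf{e}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\seg}[2]{[\![#1,#2]\!]}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{result}{Result}[section]
\newtheorem{definition}[lemma]{Definition}
\newtheorem{assumption}{Assumption}

\title{Large deviations for the effective conductance\\ of random resistor networks with Weibull tails}
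\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the effective conductance between opposite faces of a cube of side $n$ in $\Z^d$, $d\ge2$, when the edge conductances are i.i.d., possibly zero, and have a Weibull tail of shape $\alpha\in(0,1)$. We find the logarithmic asymptotics of the probability that it exceeds its typical value by a fixed factor. The speed is $n^{1+\alpha(d-1)}$, and the rate is given by a variational problem that couples a Dirichlet energy with the Gilbert energy of branched transport. If $\alpha\le(d-3)/(d-1)$, the deviation is always produced by one straight wire. Otherwise there is a critical factor below which the optimal network exchanges current with the surrounding medium and, for $d\ge3$, has infinite length.
\end{abstract}

\section{Introduction}

Random resistor networks have been studied for several decades. The typical behaviour of their effective conductance is by now well understood, while much less is known about its rare fluctuations. Early results on the conductance between opposite faces of a cube can be found in \cite{GK84}. The law of large numbers belongs to homogenization theory (\cite{JKO94}), and is proved under minimal assumptions in \cite{Fa21}. The order of the variance was found in \cite{We97} and \cite{BBR07}, and central limit theorems for related boundary conditions in \cite{BSW14} and \cite{Ro16}. For conductances bounded away from zero and infinity, Proposition 3.2 of \cite{BBR07} shows that a fixed relative deviation has probability exponentially small in the volume. Tail estimates under weaker ellipticity conditions appear in \cite{Bo09}. These are concentration bounds, and they do not identify a decay rate.

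Rates are known for the maximal flow, which is the $\ell^1$ counterpart of the effective conductance. Its upper deviations are of volume order under an exponential moment condition (\cite{Th07}, \cite{CT11}), and a large deviation principle in general domains is proved for bounded capacities in \cite{DT20}. For tails of the form $\exp\{-t^\alpha\}$ with $\alpha\in(0,1)$, a deviation is instead caused by a vanishing fraction of very large variables. This is known for sums (\cite{Na69}), Wigner matrices (\cite{BC14}) and first passage times (\cite{CN23}). In this paper we determine the upper tail of the effective conductance for such laws. To our knowledge, no rate was previously known in this setting. A bounded number of large edges cannot produce the deviation, because the ordinary edges around them cannot supply enough current. The large edges have to form a structure of macroscopic size, and its geometry enters the rate.

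Let $\cC_n$ be the normalized conductance of a cube of side $n$, and let $\bar a$ be its limit. We assume only that the edge conductances satisfy $\log\P(a>t)\sim-ct^\alpha$ and that the positive edges are supercritical. We prove that
\[
\log\P(\cC_n\ge\lambda\bar a)\sim-c\,\bar a^{\alpha}J(\lambda)\,n^{1+\alpha(d-1)},\qquad\lambda>1,
\]
where $J$ depends only on $d$ and $\alpha$. The function $J$ is a minimum over currents that consist of a square integrable field and a network of wires. The wires are charged the energy of \cite{Gi67} with exponent $2\alpha/(1+\alpha)$. Conditionally on the rare event, the electric current approaches the set of minimizers. We also solve the variational problem in a large range: $J(\lambda)=(\lambda-1)^\alpha$ exactly when $\lambda\ge\lambda_*$, for a threshold $\lambda_*\in[1,1/\alpha]$. This threshold exceeds $1$ if and only if $\alpha>(d-3)/(d-1)$, and in that case $J(1+\delta)$ is of order $\delta^{(1+\alpha(d-1))/d}$ for small $\delta$.

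Several deterministic ingredients have a history. Optimizing conductances under a concave budget leads to a concave cost for the currents, as in \cite{BM07} and \cite{Du07}. The continuum theory of such costs is known as branched transport (\cite{Xi03}, \cite{BCM09}). Slicing is used to prove lower semicontinuity of these costs in \cite{CDMS17}, building on \cite{Wh99}, and averaging over a shifted grid goes back to \cite{FF60}. The dimension of the sets that a branched network can reach is studied in \cite{DS07}, and its competition with a negative Sobolev norm in \cite{DGR23}. The additional difficulty here is that the wires lie in a degenerate random medium, on which their position may depend.

The paper is organized as follows. Section~\ref{s:model} introduces the model, the rate function and the tools that connect the lattice with the continuum. The main results are in Sections~\ref{s:ld}, \ref{s:rate} and \ref{s:transition}, which treat the tail asymptotics, the behaviour of the rate near the typical value, and the transition at $\lambda_*$. The longer proofs are collected in Section~\ref{s:proofs}. An appendix verifies the standard facts on percolation and correctors that we use.

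\section{Model description and preliminary results}\label{s:model}

\subsection{The model}

Let $d\ge2$, and let $\ve_1,\dots,\ve_d$ be the standard basis. We write $e=(x,i)$ for the edge of $\Z^d$ from $x$ to $x+\ve_i$, and $\nabla u(e)=u(x+\ve_i)-u(x)$. The conductances $a(e)\in[0,\infty)$ are i.i.d.\ and satisfy the following assumptions throughout.

\begin{assumption}\label{a:tail}
There are $\alpha\in(0,1)$ and $c\in(0,\infty)$ such that $\log\P(a(e)>t)\sim-ct^\alpha$ as $t\to\infty$.
\end{assumption}

\begin{assumption}\label{a:perc}
$\P(a(e)>0)>p_c$, where $p_c$ is the threshold of bond percolation on $\Z^d$.
\end{assumption}

We set
\[
v_n=n^{1+\alpha(d-1)},\qquad\beta=\frac{2\alpha}{1+\alpha},\qquad\gamma=\frac{1+\alpha(d-1)}{d}.
\]
The letter $K$ denotes a finite constant that does not depend on $n$ and may change from line to line. We write $\|\cdot\|$ for the $L^2$ norm and use the convention $0/0=0$.

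Let $\Lambda_n=\{0,\dots,n\}^d$, with edge set $E_n$. The faces $\{x_1=0\}$ and $\{x_1=n\}$ are the \emph{electrodes}. A \emph{potential} is a function $u:\Lambda_n\to\R$ that equals $0$ on the left electrode and $1$ on the right one. The normalized effective conductance is
\begin{equation}\label{e:C}
\cC_n=\cC_n(a)=n^{2-d}\min\Big\{\sum_{e\in E_n}a(e)\nabla u(e)^2:\ u\text{ is a potential}\Big\}.
\end{equation}
It is non-decreasing in $a$, and there is always a minimizer with values in $[0,1]$.

A function $f:E_n\to\R$ is a \emph{unit flow} if $\sum_ef(e)\nabla u(e)=1$ for every potential $u$. Equivalently, $f$ obeys the node law off the electrodes and carries a total of $1$ from left to right. In particular, $\sum f\nabla u=0$ whenever $u$ vanishes on both electrodes. If $\cC_n>0$ and $u$ is a minimizer in \eqref{e:C}, the \emph{current} $f=n^{2-d}a\nabla u/\cC_n$ is a unit flow that does not depend on the choice of $u$. It satisfies
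\begin{equation}\label{e:current}
n^{d-2}\sum_{e\in E_n}\frac{f(e)^2}{a(e)}=\frac1{\cC_n},\qquad|f|\le1.
\end{equation}
For the second property, test $f$ with the potentials $\one\{u>t\}$, $t\in[0,1)$, and note that all terms of the sum are non-negative.

\subsection{Streams and the rate function}

Let $Q=[0,1]^d$. We describe a system of wires in $Q$ by the points at which it crosses the coordinate hyperplanes.

\begin{definition}\label{d:stream}
A \emph{network} $T$ consists of measurable families $(T_i(s))_{s\in[0,1]}$, $i=1,\dots,d$, where $T_i(s)$ is a purely atomic finite signed measure on $Q\cap\{x_i=s\}$, such that $\sum_i\int_0^1|T_i(s)|(Q)\,ds<\infty$ and
\[
M(T):=\sum_{i=1}^d\int_0^1\sum_{x}\big|T_i(s)(\{x\})\big|^\beta\,ds<\infty .
\]
We identify $T$ with the vector measure whose components are $\int_0^1T_i(s)\,ds$. Its \emph{length} is $L(T)=\sum_i\int_0^1\#\{\text{atoms of }T_i(s)\}\,ds\in[0,\infty]$.

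A \emph{stream} is a pair $(\sigma,T)$ of a field $\sigma\in L^2(Q;\R^d)$ and a network $T$ such that $F=\sigma\,dx+T$ satisfies
\begin{equation}\label{e:stream}
\int\nabla\phi\cdot dF=\phi_1-\phi_0
\end{equation}
for every $\phi\in C^1(\R^d)$ that takes constant values $\phi_0$ on $\{x_1=0\}$ and $\phi_1$ on $\{x_1=1\}$.
\end{definition}

Let $\seg yz$ be the vector measure of the oriented segment from $y$ to $z$, so that $\int\nabla\phi\cdot d\seg yz=\phi(z)-\phi(y)$. Then $M(r\seg yz)=|r|^\beta|z-y|_1$, so $M$ is Gilbert's energy for the $\ell^1$ length. Since $\beta<1$, $M$ is countably subadditive. The current that the network carries across $\{x_1=s\}$ is $q(s):=T_1(s)(Q)$. Testing \eqref{e:stream} with functions of $x_1$ gives
\begin{equation}\label{e:slice}
q(s)+\int_{[0,1]^{d-1}}\sigma_1(s,y)\,dy=1\qquad\text{for a.e.\ }s.
\end{equation}
In particular, $\|\sigma\|<1$ forces $M(T)>0$.

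For $\lambda>1$, define the cost of a stream and the rate function by
\begin{equation}\label{e:J}
I_\lambda(\sigma,T)=
\begin{cases}
\dfrac{M(T)^{1+\alpha}}{(\lambda^{-1}-\|\sigma\|^2)^{\alpha}}&\text{if }\|\sigma\|^2<\lambda^{-1},\\[2mm]
\infty&\text{otherwise},
\end{cases}
\qquad J(\lambda)=\inf_{(\sigma,T)}I_\lambda(\sigma,T).
\end{equation}
A stream that attains the infimum is called \emph{optimal}. The simplest candidates are the \emph{single-wire streams}
\begin{equation}\label{e:wire}
\sigma=\lambda^{-1}\ve_1,\qquad T=(1-\lambda^{-1})\seg y{y+\ve_1},\qquad y\in Q,\ y_1=0 .
\end{equation}
Their cost is $(\lambda-1)^\alpha$, and hence $J(\lambda)\le(\lambda-1)^\alpha$.

\subsection{Lattice flows and their limits}

To $f:E_n\to\R$ we attach a step field, a vector measure and a discrete Gilbert energy:
\[
\hat f=n^{d-1}\!\!\sum_{(x,i)\in E_n}\!\!f(x,i)\,\ve_i\one_{(x+[0,1)^d)/n},\qquad
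\mu[f]=\!\!\sum_{(x,i)\in E_n}\!\!f(x,i)\seg{\tfrac xn}{\tfrac{x+\ve_i}n},\qquad
M_n(f)=\frac1n\sum_{e\in E_n}|f(e)|^\beta .
\]
Note that $\|\hat f\|^2=n^{d-2}\sum f^2$. Fix a sequence $(h_k)$ that is uniformly dense among the continuous vector fields on $Q$ vanishing where $x_1\in\{0,1\}$. We compare vector measures through
\[
\dist(F,F')=\sum_{k\ge1}2^{-k}\Big(1\wedge\Big|\int h_k\cdot d(F-F')\Big|\Big).
\]
The next two propositions are deterministic and are proved in Section~\ref{s:proofs}. In both, a unit flow is split into a bulk part $b_n$ and a wire part $\theta_n$.

\begin{proposition}\label{p:compact}
Let $f_n=b_n+\theta_n$ be unit flows, with $n$ tending to infinity along some sequence. Suppose that $|\theta_n|\le1$, that $M_n(\theta_n)$ is bounded, and that $\hat b_n$ is bounded in $L^{4/3}$. Then there are $\sigma\in L^{4/3}(Q;\R^d)$ and a network $T$ such that $F=\sigma\,dx+T$ satisfies \eqref{e:stream} and, along a subsequence,
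\[
\hat b_n\rightharpoonup\sigma\text{ in }L^{4/3},\qquad\dist(\mu[f_n],F)\to0,\qquad M(T)\le\liminf M_n(\theta_n).
\]
\end{proposition}

\begin{proposition}\label{p:discrete}
For every stream $(\sigma,T)$ there are unit flows $f_n=b_n+\theta_n$ such that
\begin{itemize}
\item[i)] $\hat b_n\to\sigma$ in $L^2$, and $b_n(x,i)=\theta_n(x,i)=0$ unless $x/n$ is within distance $d/n$ of the support of $\sigma$ or of $T$;
\item[ii)] $\limsup M_n(\theta_n)\le M(T)$ and $|\supp\theta_n|=o(v_n)$.
\end{itemize}
If $L(T)<\infty$, there are also unit flows that satisfy i) and $|\supp\theta_n|=O(n)$.
\end{proposition}

\subsection{Percolation and homogenization}

Fix $\eta>0$ with $\P(a(e)\ge\eta)>p_c$, and call $e$ \emph{open} if $a(e)\ge\eta$. Let $\pi(x)$ be the point of the infinite open cluster closest to $x$ in the $\ell^1$ norm, with ties broken by the lexicographic order of $\pi(x)-x$. Let $D^*(x,y)$ be the length of a shortest open path from $\pi(x)$ to $\pi(y)$. The second of the following estimates rests on \cite{AP96}.

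\begin{result}[Section 2 of \cite{GM10}]\label{r:perc}
There is $K<\infty$ such that $\P(|\pi(0)|_1>t)\le Ke^{-t/K}$ for all $t>0$, and $\P(D^*(0,y)>t)\le Ke^{-t/K}$ for all $y\in\Z^d$ and $t\ge K|y|_1$.
\end{result}

Let $R(x)$ be the least integer $R\ge1$ with the following properties: $|\pi(x)-x|_1\le R$, and open paths of length at most $R$ join $\pi(x)$ to $\pi(y)$ for each neighbour $y$ of $x$, and to each of the half-spaces $\{z:z_1<x_1\}$ and $\{z:z_1>x_1\}$. These paths lie in the set $\cB(x)$ of edges whose endpoints are both within $\ell^1$ distance $2R(x)$ of $x$.

\begin{lemma}\label{l:R}
The variable $R(0)$ has an exponential tail, and $\#\{x:e\in\cB(x)\}$ is square integrable. For every deterministic $G:\Z^d\to[0,\infty)$,
\[
\E\sum_e\Big(\sum_xG(x)\one\{e\in\cB(x)\}\Big)^2\le K\sum_xG(x)^2 .
\]
\end{lemma}

Let $\tau_x$ denote the shifts of the environment, and put $D_i\varphi=\varphi\circ\tau_{\ve_i}-\varphi$. A function of $a$ is \emph{local} if it depends on finitely many edges. The homogenized conductance is
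\[
\bar a=\inf\Big\{\E\sum_{i=1}^da(0,i)\big(\delta_{i1}+D_i\varphi\big)^2:\ \varphi\text{ bounded and local}\Big\}.
\]
This is the constant in the law of large numbers for $\cC_n$. We need only the following standard properties, which are proved in Appendix~\ref{s:app} together with Lemma~\ref{l:R}.

\begin{lemma}\label{l:corr}
We have $0<\bar a<\infty$. Moreover:
\begin{itemize}
\item[i)] For each $\eps>0$ there are bounded local functions $\varphi_1,\dots,\varphi_d$ such that
\[
\E\sum_ia(0,i)\Big(\xi_i+\sum_k\xi_kD_i\varphi_k\Big)^2\le(\bar a+\eps)|\xi|^2\qquad\text{for all }\xi\in\R^d.
\]
\item[ii)] There are integrable fields $j^k(x,i)=j^k(0,i)\circ\tau_x$, $k=1,\dots,d$, that obey the node law at every vertex, vanish off the infinite cluster of edges with positive conductance, and satisfy
\[
\E j^k(0,i)=\bar a\,\delta_{ik},\qquad\E\sum_i\frac{j^k(0,i)j^l(0,i)}{a(0,i)}=\bar a\,\delta_{kl}.
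\]
\end{itemize}
\end{lemma}

\section{Large deviations for the effective conductance}\label{s:ld}

This section contains the tail asymptotics and the description of the current under the rare event. On $\{\cC_n>0\}$, write $F_n=\mu[f]$, where $f$ is the current. Both theorems rest on the next two propositions, whose proofs are in Section~\ref{s:proofs}.

\begin{proposition}\label{p:upper}
Let $\lambda>1$ and $t\in[0,\infty)$. Suppose that events $A_n\subseteq\{\cC_n\ge\lambda\bar a\}$ satisfy $\limsup_nv_n^{-1}\log\P(A_n)\ge-c\,\bar a^\alpha t$. Then there are a stream $(\sigma,T)$ with $I_\lambda(\sigma,T)\le t$, integers $n_k\to\infty$, and environments in $A_{n_k}$ along which $\dist(F_{n_k},\sigma\,dx+T)\to0$.
\end{proposition}

\begin{proposition}\label{p:lower}
For every $\lambda>1$ and every stream $(\sigma,T)$,
\[
\liminf_{n\to\infty}\frac1{v_n}\log\P(\cC_n\ge\lambda\bar a)\ge-c\,\bar a^\alpha I_\lambda(\sigma,T).
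\]
\end{proposition}

\begin{theorem}\label{t:main}
Under Assumptions~\ref{a:tail} and \ref{a:perc}, for every $d\ge2$ and $\lambda>1$,
\[
\lim_{n\to\infty}\frac{1}{n^{1+\alpha(d-1)}}\log\P(\cC_n\ge\lambda\bar a)=-c\,\bar a^{\alpha}J(\lambda).
\]
\end{theorem}

\begin{proof}
The lower bound follows by optimizing over the stream in Proposition~\ref{p:lower}. In particular, the upper limit equals $-c\,\bar a^\alpha t$ for some $t\in[0,\infty)$. Proposition~\ref{p:upper}, applied to $A_n=\{\cC_n\ge\lambda\bar a\}$, gives $J(\lambda)\le t$.
\end{proof}

\begin{theorem}\label{t:cond}
Let $\lambda>1$. The set $\mathcal O_\lambda$ of measures $\sigma\,dx+T$ with $(\sigma,T)$ optimal is non-empty, and for every $\eps>0$,
\[
\limsup_{n\to\infty}\frac1{v_n}\log\P\big(\dist(F_n,\mathcal O_\lambda)\ge\eps\ \big|\ \cC_n\ge\lambda\bar a\big)<0 .
\]
\end{theorem}

\begin{proof}
By Theorem~\ref{t:main}, Proposition~\ref{p:upper} applies to $\{\cC_n\ge\lambda\bar a\}$ with $t=J(\lambda)$, so an optimal stream exists. If the upper limit were zero, the proposition would also apply, with the same $t$, to $A_n=\{\cC_n\ge\lambda\bar a,\ \dist(F_n,\mathcal O_\lambda)\ge\eps\}$. It would give currents at distance at least $\eps$ from $\mathcal O_\lambda$ that converge to an element of $\mathcal O_\lambda$, which is impossible.
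\end{proof}

\section{Asymptotics of the rate function}\label{s:rate}

We now show that $J$ is positive and continuous, and we study it near $\lambda=1$. Continuity is obtained by adding one wire to a given stream. This is the device of Lemma 4.1 in \cite{BRZ22}, where one jump is added to a given path.

\begin{lemma}\label{l:holder}
For $\lambda>1$ and $\delta>0$, we have $0\le J(\lambda+\delta)-J(\lambda)\le\delta^\alpha$.
\end{lemma}

\begin{proof}
Monotonicity is clear from \eqref{e:J}. Given a stream of finite cost $I=I_\lambda(\sigma,T)$, put $r=\delta/(\lambda+\delta)$, $\sigma'=(1-r)\sigma$ and $T'=(1-r)T+r\seg0{\ve_1}$. Then $(\lambda+\delta)^{-1}-\|\sigma'\|^2=D_1+D_2$, where $D_1=(1-r)^2(\lambda^{-1}-\|\sigma\|^2)$ and $D_2=r^2/\delta$. By subadditivity and H\"older's inequality,
\[
M(T')\le(ID_1^\alpha)^{\frac1{1+\alpha}}+(\delta^\alpha D_2^\alpha)^{\frac1{1+\alpha}}\le\big((I+\delta^\alpha)(D_1+D_2)^\alpha\big)^{\frac1{1+\alpha}} .
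\]
Thus $I_{\lambda+\delta}(\sigma',T')\le I+\delta^\alpha$.
\end{proof}

The following two lemmas are proved in Section~\ref{s:proofs}. The first limits the amount by which a network can lower the energy of the bulk. The second provides a closed circuit that runs partly in wires and partly in the bulk. In it, networks in $\R^d$ are defined as in $Q$, with $s$ ranging over $\R$.

\begin{lemma}\label{l:iso}
There is $K=K(d,\alpha)$ such that $(1-\|\sigma\|^2)^{\gamma+\alpha}\le KM(T)^{1+\alpha}$ for every stream with $\|\sigma\|<1$.
\end{lemma}

\begin{lemma}\label{l:dipole}
If $\alpha>(d-3)/(d-1)$, there are a field $\sigma^\circ\in L^2(\R^d;\R^d)$ and a network $T^\circ$, both compactly supported, such that $\sigma^\circ dx+T^\circ$ is divergence free and $T^\circ_1(\R^d)=1$.
\end{lemma}

\begin{theorem}\label{t:small}
There is $K=K(d,\alpha)$ such that $J(1+\delta)\ge\delta^\gamma/K$ for all $\delta\in(0,1]$. If $\alpha>(d-3)/(d-1)$, then also $J(1+\delta)\le K\delta^\gamma$ for all $\delta\in(0,1]$.
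\end{theorem}

\begin{proof}
Let $\lambda=1+\delta$. If $\|\sigma\|^2<\lambda^{-1}$, Lemma~\ref{l:iso} gives
\[
KI_\lambda(\sigma,T)\ge(1-\|\sigma\|^2)^\gamma\ge(1-\lambda^{-1})^\gamma\ge(\delta/2)^\gamma .
\]
For the upper bound it suffices to treat small $\delta$, because $J(1+\delta)\le\delta^\alpha$. Testing the circuit of Lemma~\ref{l:dipole} with $\phi(x)=x_1$ shows that $\int\sigma_1^\circ=-1$. Let $r=\|\sigma^\circ\|^{-2}$, define $\ell$ by $r\ell^d=2\delta$, and let $z$ be the centre of $Q$. Put $\sigma=\ve_1+r\sigma^\circ((\cdot-z)/\ell)$. Let $T$ be obtained from $T^\circ$ by moving each atom from $x$ to $z+\ell x$ and multiplying its mass by $r\ell^{d-1}$. For small $\delta$ this is a stream, with
\[
\|\sigma\|^2=1-2r\ell^d+r^2\ell^d\|\sigma^\circ\|^2=1-2\delta,\qquad M(T)=r^\beta\ell^{1+\beta(d-1)}M(T^\circ).
\]
Now $\lambda^{-1}-\|\sigma\|^2\ge\delta$, and
\begin{equation}\label{e:exp}
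(1+\alpha)\frac{1+\beta(d-1)}d=\gamma+\alpha .
\end{equation}
Hence $I_\lambda(\sigma,T)\le K\delta^\gamma$.
\end{proof}

\section{The transition to a single wire}\label{s:transition}

We next decide when the single-wire streams \eqref{e:wire} are optimal. The answer depends on whether a network can exchange current with the bulk. The proof of the following lemma shows that this requires more than $O(n^{d-2})$ wire edges on the lattice.

\begin{lemma}\label{l:noexchange}
Let $(\sigma,T)$ be a stream. If $\alpha\le(d-3)/(d-1)$, or if $d\ge3$ and $L(T)<\infty$, then $q$ is a.e.\ constant.
\end{lemma}

\begin{proof}
The first condition means that $v_n\le n^{d-2}$. So in both cases Proposition~\ref{p:discrete} gives unit flows $b_n+\theta_n$ with $\hat b_n\to\sigma$ in $L^2$, for which the set $V_n$ of endpoints of edges in $\supp\theta_n$ has size $O(n^{d-2})$. Let $\zeta\in C_c^1(0,1)$ and $\zeta_n(x)=\zeta(x_1/n)$. The function $\zeta_n-\zeta_n\one_{V_n}$ vanishes on the electrodes and on $V_n$. Testing the flow with it, and then using the Cauchy--Schwarz inequality, we get
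\[
\Big|\sum b_n\nabla\zeta_n\Big|=\Big|\sum b_n\nabla(\zeta_n\one_{V_n})\Big|\le K\Big(n^{d-2}\sum_{e\text{ touching }V_n}b_n(e)^2\Big)^{1/2}.
\]
The last bracket is at most the integral of $|\hat b_n|^2$ over a set of vanishing volume. It tends to zero because $\hat b_n$ converges in $L^2$. Hence $\int\sigma_1\zeta'(x_1)\,dx=0$, and the claim follows from \eqref{e:slice}.
\end{proof}

\begin{theorem}\label{t:transition}
There is $\lambda_*=\lambda_*(d,\alpha)\in[1,1/\alpha]$ such that the following hold for $\lambda>1$.
\begin{itemize}
\item[i)] If $\lambda\ge\lambda_*$, then $J(\lambda)=(\lambda-1)^\alpha$. If $\lambda>\lambda_*$, the optimal streams are exactly the single-wire streams.
\item[ii)] If $\lambda<\lambda_*$, then $J(\lambda)<(\lambda-1)^\alpha$. For every optimal stream, $q$ is not a.e.\ constant, and $L(T)=\infty$ if $d\ge3$.
\item[iii)] We have $\lambda_*>1$ if and only if $\alpha>(d-3)/(d-1)$.
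\end{itemize}
\end{theorem}

\begin{proof}
For a stream, put $\bar q=\int_0^1q$, $Z=\|\sigma-\ve_1\|^2$ and $H=M(T)^{2/\beta}$. By \eqref{e:slice} and the subadditivity of $|\cdot|^\beta$,
\begin{equation}\label{e:ZH}
\|\sigma\|^2=1-2\bar q+Z,\qquad Z\ge\int_0^1q^2\ge\bar q^{\,2},\qquad M(T)\ge\int_0^1|q|^\beta .
\end{equation}
Let $q_\lambda=1-\lambda^{-1}$ and $G_\lambda=(\lambda-1)(Z-\bar q^{\,2})+H-\bar q^{\,2}$. Expanding the square gives
\begin{equation}\label{e:square}
\|\sigma\|^2+\frac H{\lambda-1}-\frac1\lambda=\frac{(q_\lambda-\bar q)^2}{q_\lambda}+\frac{G_\lambda}{\lambda-1}.
\end{equation}
Since $H^\alpha=M(T)^{1+\alpha}$, the left side is negative exactly when $I_\lambda(\sigma,T)<(\lambda-1)^\alpha$. Such a stream therefore has $G_\lambda<0$. Conversely, suppose that $G_\lambda<0$, so that $\bar q\ne0$. Replacing the stream by $(\ve_1+r(\sigma-\ve_1),rT)$ multiplies $\bar q$ by $r$ and $G_\lambda$ by $r^2$. The choice $r=q_\lambda/\bar q$ makes \eqref{e:square} negative. We conclude that
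\[
J(\lambda)<(\lambda-1)^\alpha\quad\Longleftrightarrow\quad G_\lambda<0\text{ for some stream}.
\]
For each stream, $G_\lambda$ is affine and non-decreasing in $\lambda$. So the set of $\lambda>1$ with this property is a possibly empty open interval $(1,\lambda_*)$. By H\"older's inequality, \eqref{e:ZH} and the inequality of arithmetic and geometric means,
\[
\bar q^{\,2}\le\Big(\int q^2\Big)^{1-\alpha}\Big(\int|q|^\beta\Big)^{1+\alpha}\le Z^{1-\alpha}H^\alpha\le(1-\alpha)Z+\alpha H .
\]
This says that $G_{1/\alpha}\ge0$, and so $\lambda_*\le1/\alpha$.

To complete i), let $(\sigma,T)$ be optimal for some $\lambda>\lambda_*$. Then \eqref{e:square} vanishes, and since $G_\lambda\ge0$ we get $\bar q=q_\lambda$ and $G_\lambda=0$. As $G_{\lambda'}\ge0$ for $\lambda'\in(\lambda_*,\lambda)$, it follows that $Z=H=\bar q^{\,2}$. The equality $Z=\bar q^{\,2}$ forces $\sigma=\lambda^{-1}\ve_1$ and $q\equiv q_\lambda$. The equality $M(T)=q_\lambda^\beta$ then forces $T_i=0$ for $i\ne1$, and forces $T_1(s)$ to be a single atom for a.e.\ $s$. Testing \eqref{e:stream} with $\zeta(x_1)\psi(x_2,\dots,x_d)$, $\zeta\in C_c^1(0,1)$, shows that the transverse position of this atom does not depend on $s$.

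If $q$ is constant, then $H\ge\bar q^{\,2}$ by \eqref{e:ZH}, and so $G_\lambda\ge0$ for every $\lambda>1$. Together with Lemma~\ref{l:noexchange}, this proves ii) and shows that $\lambda_*=1$ when $\alpha\le(d-3)/(d-1)$. In the opposite case Theorem~\ref{t:small} gives $J(1+\delta)<\delta^\alpha$ for small $\delta$, because $\gamma>\alpha$. This proves iii).
\end{proof}

As an example, take $\P(a(e)>t)=e^{-\sqrt t}$. In every dimension,
\[
\log\P(\cC_n\ge\lambda\bar a)\sim-\sqrt{\bar a(\lambda-1)}\;n^{(d+1)/2},\qquad\lambda\ge2 .
\]
For $d\ge5$ this formula holds for all $\lambda>1$. For $d=2,3,4$ it fails near $\lambda=1$, where the rate vanishes with exponent $3/4$, $2/3$ and $5/8$, respectively. We do not compute the exact value of $\lambda_*$ when it exceeds $1$.

\section{Complementary proofs}\label{s:proofs}

\subsection{Proof of Proposition~\ref{p:compact}}

The node law makes the slices of the total flow converge. We then separate the wires from the bulk within each slice.

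Pass to a subsequence along which $\hat b_n\rightharpoonup\sigma$ in $L^{4/3}$. Since $|\theta_n|\le|\theta_n|^\beta$, we have $n^{-1}\sum|f_n|\le K$. Fix $i$, and write points as $(s,y)$, where $s$ is the $i$th coordinate. Let $Y=[0,1]^{d-1}$ if $i=1$. If $i\ne1$, let $Y$ be this cube without the two faces $\{x_1=0\}$ and $\{x_1=1\}$. Choose a countable family $\mathcal D\subset C^1(\R^{d-1})$ of functions that vanish on the removed faces and whose restrictions are dense in $C_0(Y)$. For $s\in[0,1)$, put
\[
\nu_n(s)=\sum_{x_i=\lfloor ns\rfloor}f_n(x,i)\delta_{x^\perp/n},\qquad
T_n(s)=\sum_{x_i=\lfloor ns\rfloor}\theta_n(x,i)\delta_{x^\perp/n},\qquad
m_n(s)=\sum_{x_i=\lfloor ns\rfloor}|\theta_n(x,i)|^\beta,
\]
where $x^\perp$ is $x$ without its $i$th coordinate. Let $\sigma_n(s)$ be the $i$th component of $\hat b_n(s,\cdot)$.

Let $\psi\in\mathcal D$ and $0<k<n$. The function $\psi(x^\perp/n)\one\{x_i=k\}$ vanishes on the electrodes. Testing $f_n$ with it shows that the jump of $s\mapsto\langle\nu_n(s),\psi\rangle$ at $k/n$ is at most $Kn^{-1}\sum|f_n(e)|$, where the sum runs over the edges inside $\{x_i=k\}$. These functions of $s$ are therefore bounded in variation. They are also bounded in $L^1$, and hence uniformly bounded. By Helly's theorem and a diagonal argument, we may assume that $\langle\nu_n(s),\psi\rangle$ converges for all $s$, all $\psi\in\mathcal D$ and all $i$.

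For $\eps>0$, let $X_n(s)=m_n(s)+\eps\|\sigma_n(s)\|_{L^{4/3}}^{4/3}$. Then $\int_0^1X_n\le\int_0^1m_n+K\eps$, so $\liminf X_n(s)<\infty$ for a.e.\ $s$. Fix such an $s$, and any subsequence along which $X_n(s)$ is bounded. The $k$th largest atom of $T_n(s)$ has absolute mass at most $(m_n(s)/k)^{1/\beta}$, which is summable in $k$ uniformly along the subsequence. Extract a further subsequence along which the mass and position of the $k$th largest atom converge for every $k$, and along which $\sigma_n(s)$ converges weakly in $L^{4/3}$. Then $T_n(s)$ converges against $C_0(Y)$ to a purely atomic measure $T'$ on $Y$, and $\sigma_n(s)\rightharpoonup\sigma'$. Moreover,
\[
\langle T'+\sigma'dy,\psi\rangle=\lim_n\langle\nu_n(s),\psi\rangle,\qquad\psi\in\mathcal D,
\]
because replacing the Dirac masses of the bulk part by $\sigma_n(s)\,dy$ changes the pairing by $O(1/n)$.

The right side does not depend on the subsequence. Neither, then, do the atomic part $T'$ and the density $\sigma'$. We call them $T_i(s)$ and $\sigma'(s)$. Their sum is measurable in $s$, being determined by limits of measurable functions, and so both are measurable. Take a subsequence that realizes $\liminf X_n(s)$. By Fatou's lemma and subadditivity, both the total variation of $T_i(s)$ and $\sum_y|T_i(s)(\{y\})|^\beta$ are at most $\liminf X_n(s)$. Integrating, letting $\eps\downarrow0$ and summing over $i$, we see that $T$ is a network with $M(T)\le\liminf M_n(\theta_n)$.

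It remains to identify $\sigma'$. Take $\eps=1$. For every $\ell$, the uniqueness of the limits gives
\[
\one\{X_n(s)\le\ell\}\,\langle\sigma_n(s)-\sigma'(s),\psi\rangle\to0\qquad\text{for a.e.\ }s,
\]
and $\{X_n>\ell\}$ has measure at most $K/\ell$. Thus $\langle\sigma_n(s),\psi\rangle\to\langle\sigma'(s),\psi\rangle$ in measure. The sequence is bounded in $L^{4/3}(ds)$, so it also converges in $L^1(ds)$. Hence $\sigma'(s)=\sigma_i(s,\cdot)$ for a.e.\ $s$.

By bounded convergence, the $i$th component of $\mu[f_n]$ converges to that of $F$ against all products $\zeta(s)\psi(y)$ with $\zeta\in C[0,1]$ and $\psi\in\mathcal D$. The masses are bounded, so it converges against all of $C_0([0,1]\times Y)$. This class contains the $i$th components of the fields $h_k$. It also contains $\partial_i\phi$ for every $\phi$ allowed in \eqref{e:stream}. Since $\mu[f_n]$ satisfies \eqref{e:stream} exactly, so does $F$. \qed

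\subsection{Proof of Proposition~\ref{p:discrete}}

We record the flux of $F=\sigma\,dx+T$ through the faces of a randomly shifted grid. Extend $F$ by zero outside $Q$. For $z\in\R^d$, let $P_i(z)=\{y\in z+(-1/n,0]^d:y_i=z_i\}$ and
\[
\Phi_i(z)=\int_{P_i(z)}\sigma_i+T_i(z_i)(P_i(z)),
\]
where the integral is $(d-1)$-dimensional. Let $U$ be uniform on $(0,1)^d$. For $(x,i)\in E_n$, let $b^U(x,i)$ and $\theta^U(x,i)$ be the two terms of $\Phi_i((x+U)/n)$.

Given $\zeta\in C_c^\infty((1/n,1)\times\R^{d-1})$, put $\phi(y)=\int_{y+[0,1/n)^d}\zeta$. This function vanishes when $y_1\in\{0,1\}$. By Fubini's theorem and \eqref{e:stream},
\[
\int\zeta(z)\sum_i\big(\Phi_i(z)-\Phi_i(z-\ve_i/n)\big)\,dz=-\int\nabla\phi\cdot dF=0 .
\]
Faces that correspond to edges leaving $\Lambda_n$ sideways lie outside $Q$ and carry no flux. So, almost surely, $b^U+\theta^U$ obeys the node law at every vertex with $0<x_1<n$. By \eqref{e:slice}, it is a unit flow.

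Jensen's inequality gives $\E\|\widehat{b^U}\|^2\le\|\sigma\|^2$. If $\sigma$ is continuous with compact support in $(0,1)^d$, then $\widehat{b^U}\to\sigma$ uniformly. By linearity and density, $\E\|\widehat{b^U}-\sigma\|^2\to0$ for every $\sigma\in L^2$. Next, for $\eps\in(0,\infty]$ the function $r\mapsto(|r|\wedge\eps)^\beta$ is subadditive, and therefore
\begin{equation}\label{e:crofton}
\E\,\frac1n\sum_e\big(|\theta^U(e)|\wedge\eps\big)^\beta\le\sum_i\int_0^1\sum_x\big(|T_i(s)(\{x\})|\wedge\eps\big)^\beta ds .
\end{equation}
The right side equals $M(T)$ for $\eps=\infty$, and it tends to zero as $\eps\downarrow0$ by dominated convergence.

Let $\eps_n=n^{-(d-1)(1+\alpha)/2}$, so that $\eps_n^{2-\beta}=n^{1-d}$ and $n\eps_n^{-\beta}=v_n$. Put
\[
X_n=\|\widehat{b^U}-\sigma\|^2+\frac1n\sum_e\big(|\theta^U(e)|\wedge\eps_n\big)^\beta .
\]
We have shown that $\E X_n\le\delta_n^2$ for some positive $\delta_n\to0$. Hence we can fix a value of $U$ for which $b^U+\theta^U$ is a unit flow and
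\begin{equation}\label{e:choice}
M_n(\theta^U)+X_n/\delta_n\le M(T)+\delta_n .
\end{equation}
For these values, $X_n\to0$. Now move the small wire currents into the bulk: let $\theta_n=\theta^U\one\{|\theta^U|>\eps_n\}$ and $b_n=b^U+\theta^U-\theta_n$. Then
\[
\|\hat b_n-\widehat{b^U}\|^2\le n^{d-1}\eps_n^{2-\beta}X_n=X_n,\qquad|\supp\theta_n|\le n\eps_n^{-\beta}X_n=v_nX_n .
\]
This proves i) and ii). Finally, $\E|\supp\theta^U|\le nL(T)$. If $L(T)<\infty$, we use $|\supp\theta^U|/n$ and $L(T)$ in place of $M_n(\theta^U)$ and $M(T)$ in \eqref{e:choice}, and obtain the last assertion. \qed

\subsection{Proof of Proposition~\ref{p:upper}}

Fix $0<\kappa<(d-1)(1-\alpha)/4$, so that $v_n=o(n^{d-4\kappa})$. Define the heavy edges, their cost, and the truncated environment by
\[
\cH_n=\{e\in E_n:a(e)>n^\kappa\},\qquad S_n=\sum_{e\in\cH_n}a(e)^\alpha,\qquad\tilde a=a\one\{a\le n^\kappa\}.
\]
We call a sequence of events \emph{negligible} if $v_n^{-1}$ times the logarithm of their probabilities tends to $-\infty$.

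\begin{lemma}\label{l:good}
Let $t>0$, $\eps>0$ and $g\in C_c^\infty((0,1)^d;\R^d)$.
\begin{itemize}
\item[i)] $\limsup_nv_n^{-1}\log\P(S_n>tv_n)\le-ct$.
\item[ii)] There is $K$ such that $\sum_{E_n}\tilde a^2\le Kn^d$ outside negligible events.
\item[iii)] Outside negligible events, $S_n\le tv_n$ implies that there is $\chi:\Lambda_n\to\R$ that vanishes on the electrodes and at all endpoints of heavy edges, with
\[
n^{-d}\sum_{(x,i)\in E_n}\tilde a(x,i)\big(g_i(x/n)+\nabla\chi(x,i)\big)^2\le\bar a\|g\|^2+\eps .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $0<c'<c''<c$. Since $\E e^{c''a(e)^\alpha}<\infty$,
\[
\E e^{c'S_n}\le\big(1+Ke^{-(c''-c')n^{\kappa\alpha}}\big)^{|E_n|}\to1,
\]
and i) follows from Markov's inequality. In ii), the summands are independent, have bounded means and lie in $[0,n^{2\kappa}]$. Hoeffding's inequality bounds the exceptional probability by $\exp(-n^{d-4\kappa}/K)$.

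For iii), take $\varphi_k$ from Lemma~\ref{l:corr} i), and let $\chi_0(x)=\sum_kg_k(x/n)\varphi_k(\tau_xa)$. Then
\[
\nabla\chi_0(x,i)=\sum_kg_k(x/n)D_i\varphi_k(\tau_xa)+O(1/n).
\]
If the $\varphi_k$ are chosen accurately enough and $n$ is large, the expression in iii), with $\chi_0$ in place of $\chi$, has mean at most $\bar a\|g\|^2+\eps/3$. Its summands lie in $[0,Kn^\kappa]$ and split into a bounded number of families of independent variables, because the $\varphi_k$ are local. By Hoeffding's inequality, it exceeds its mean by $\eps/3$ only on negligible events. Let $\chi$ be zero at the endpoints of heavy edges and equal to $\chi_0$ elsewhere. If $S_n\le tv_n$, then $|\cH_n|\le tv_n$, so this modification changes the sum by $O(n^\kappa v_n)=o(n^d)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:upper}]
Let $(g^m)$ be a sequence in $C_c^\infty((0,1)^d;\R^d)$ that is dense in $L^4(Q;\R^d)$. By Lemma~\ref{l:good} and the hypothesis on $\P(A_n)$, for each $k$ there are $n=n_k\ge k$ and an environment in $A_n$ with the following properties: $S_n\le(\bar a^\alpha t+1/k)v_n$, the bound in ii) holds, and the conclusion of iii) holds for $g^1,\dots,g^k$ with $\eps=1/k$. From now on we work along this deterministic sequence.

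Let $f_n$ be the current, $\theta_n=f_n\one_{\cH_n}$ and $b_n=f_n-\theta_n$. Put
\[
B_n=n^{d-2}\sum\frac{b_n^2}{\tilde a},\qquad D_n=n^{d-2}\sum\frac{\theta_n^2}{a}.
\]
By \eqref{e:current}, $|\theta_n|\le1$ and $B_n+D_n\le(\lambda\bar a)^{-1}$. We may assume that $B_n\to B$ and $D_n\to D$. Two applications of H\"older's inequality give
\begin{gather}
M_n(\theta_n)^{1+\alpha}\le n^{-1-\alpha}\Big(\sum\frac{\theta_n^2}a\Big)^\alpha S_n=D_n^\alpha\,\frac{S_n}{v_n},\label{e:budget}\\
n^{-d}\sum|n^{d-1}b_n|^{4/3}\le B_n^{2/3}\Big(n^{-d}\sum\tilde a^2\Big)^{1/3}\le K.\nonumber
\end{gather}
So Proposition~\ref{p:compact} applies. By \eqref{e:budget}, the limit $(\sigma,T)$ satisfies $M(T)^{1+\alpha}\le(\bar aD)^\alpha t$.

Let $g=g^m$, and let $\chi$ be the corresponding function from Lemma~\ref{l:good} iii). Since $\chi$ vanishes on the electrodes and $\nabla\chi$ vanishes on $\cH_n$, we have $\sum b_n\nabla\chi=0$. Consequently,
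\[
\frac2n\sum b_n(x,i)g_i(x/n)=\frac2n\sum b_n(x,i)\big(g_i(x/n)+\nabla\chi(x,i)\big)\le B_n+\bar a\|g\|^2+o(1).
\]
In the limit, $2\int\sigma\cdot g\le B+\bar a\|g\|^2$, and this extends to all $g\in L^4$. Taking $g=\bar a^{-1}\sigma\one\{|\sigma|\le\ell\}$ and letting $\ell\to\infty$, we obtain $\|\sigma\|^2\le\bar aB\le\lambda^{-1}-\bar aD$. Thus $(\sigma,T)$ is a stream with $\|\sigma\|<1$. This forces $M(T)>0$, and hence $D>0$. It follows that $I_\lambda(\sigma,T)\le M(T)^{1+\alpha}/(\bar aD)^\alpha\le t$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:lower}}

\subsubsection{A supporting lemma}

For $g\in C_c^\infty((0,1)^d;\R^d)$, define
\[
g_n(x,i)=n^{1-d}g_i(x/n),\qquad j_n(x,i)=\frac{n^{1-d}}{\bar a}\sum_kg_k(x/n)j^k(x,i).
\]
The next lemma is a version of the div-curl argument of homogenization theory. It allows us to replace the smooth flow $g_n$ by the flow $j_n$, which is adapted to the medium.

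\begin{lemma}\label{l:divcurl}
Almost surely, $n^{d-2}\sum j_n^2/a\to\|g\|^2/\bar a$, and for every $\ell<\infty$,
\[
\sup_u\Big|\sum j_n\nabla u-\sum g_n\nabla(u\circ\pi)\Big|\to0 ,
\]
where the supremum is over all $u:\Lambda_n\to[0,1]$ with $n^{2-d}\sum a\,(\nabla u)^2\le\ell$.
\end{lemma}

\begin{proof}
If $X(x)=X(0)\circ\tau_x$ is integrable, the ergodic theorem shows that, almost surely, $n^{-d}\sum\psi(x/n)X(x)\to\E X(0)\int\psi$ for all $\psi\in C_c(\R^d)$. Together with Lemma~\ref{l:corr} ii), this proves the first claim. Suppose next that $z_n$ are uniformly bounded lattice functions whose rescaled step functions converge in $L^1$ to $z$ near $\supp\psi$. Truncating $X$ and approximating $z$ by continuous functions, we get, on the same kind of almost sure event,
\begin{equation}\label{e:ergodic}
n^{-d}\sum\psi(x/n)z_n(x)X(x)\to\E X(0)\int\psi z .
\end{equation}

Let $Q'\subset(0,1)^d$ be a closed cube that contains $\supp g$ in its interior. By Lemma~\ref{l:R} and the Borel--Cantelli lemma, $\max_{\Lambda_n}R\le\sqrt n$ for large $n$, and then $\cB(x)\subseteq E_n$ for $x\in nQ'$. Let $u_n$ be any admissible functions, and put $z_n=u_n\circ\pi$ and $N(e)=\#\{x:e\in\cB(x)\}$. Summing along the open paths in the definition of $R$, and using the ergodic theorem for $N^2$, we find
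\[
\sum_{e\subset nQ'}|\nabla z_n(e)|\le d\sum_{e\in E_n\text{ open}}N(e)|\nabla u_n(e)|\le d\Big(\sum_{E_n}N^2\Big)^{1/2}\Big(\frac{\ell n^{d-2}}\eta\Big)^{1/2}=O(n^{d-1}).
\]
The rescaled step functions of $z_n$ are thus bounded in $BV(Q')$. It suffices to prove the claim along subsequences on which they converge in $L^1(Q')$ to some $z$. Summation by parts gives $\sum g_n\nabla z_n\to-\int z\operatorname{div}g$. Since $j^k$ obeys the node law, it also gives
\begin{equation}\label{e:parts}
\sum j_n\nabla u_n=-\frac{n^{-d}}{\bar a}\sum_{k,i}\sum_x\partial_ig_k(x/n)\,j^k(x,i)\,u_n(x+\ve_i)+O(1/n).
\end{equation}

We may replace $u_n(x+\ve_i)$ by $z_n(x)$ in \eqref{e:parts}. Indeed, if $j^k(x,i)\ne0$, then $x+\ve_i$ and $\pi(x)$ both belong to the unique infinite cluster of positive edges. Call $(x,i)$ $m$-good if $|j^k(x,i)|\le m$ and these two points are joined by a path of at most $m$ edges, each of conductance at least $1/m$. The error from the $m$-good edges is at most $K_mn^{-d}\sum\sqrt a\,|\nabla u_n|=O(1/n)$. By the ergodic theorem, the upper limit of the remaining error is at most $K\sum_{k,i}\E[|j^k(0,i)|;\ (0,i)\text{ is not }m\text{-good}]$, which vanishes as $m\to\infty$. After the replacement, \eqref{e:ergodic} and $\E j^k(0,i)=\bar a\delta_{ik}$ show that \eqref{e:parts} also tends to $-\int z\operatorname{div}g$.
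\end{proof}

\subsubsection{Construction of the wires}

\begin{proof}[Proof of Proposition~\ref{p:lower}]
We may assume that $\|\sigma\|^2<\lambda^{-1}$. We may also assume that the stream vanishes near the lateral sides of $Q$. To see this, push it forward under the map that contracts the last $d-1$ coordinates towards $1/2$ by a factor $\rho<1$. This does not increase $M(T)$, it multiplies $\|\sigma\|^2$ by at most $\rho^{1-d}$, and we can let $\rho\uparrow1$ at the end. Fix $w>0$ such that
\begin{equation}\label{e:w}
\frac{\|\sigma\|^2}{\bar a}+\frac{M(T)}w<\frac1{\lambda\bar a}.
\end{equation}
Take $f_n=b_n+\theta_n$ from Proposition~\ref{p:discrete}. Let $W_n=\supp\theta_n$, and let $V_n$ be the set of its endpoints. Both sets are deterministic and of size $o(v_n)$. Give the wires the conductances $w_n=wn^{d-1}|\theta_n|^{2-\beta}$. Since $\alpha(2-\beta)=\beta$,
\begin{equation}\label{e:wires}
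n^{d-2}\sum\frac{\theta_n^2}{w_n}=\frac{M_n(\theta_n)}w,\qquad\sum w_n^\alpha=w^\alpha M_n(\theta_n)\,v_n .
\end{equation}
To attach the wires to the open cluster, let $\Gamma_n$ be the union over $x\in V_n$ of a shortest lattice path from $x$ to $\pi(x)$, chosen by a deterministic rule. Put $a'=\max(a,w_n,\eta\one_{\Gamma_n})$.

\emph{Step 1: a likely event.} Let $\eps>0$, and choose $g\in C_c^\infty((0,1)^d;\R^d)$ with $\|g-\sigma\|<\eps$. Then $r_n=b_n-g_n$ satisfies $\|\hat r_n\|\le\eps$ for large $n$. Put
\[
G(x)=\sum_{e\ni x}|r_n(e)|,\qquad N_n(e)=\sum_xG(x)\one\{e\in\cB(x)\}.
\]
Let $\Omega_n$ be the event on which
\begin{gather*}
\max_{\Lambda_n}R\le\sqrt n,\qquad\sum_{x\in V_n}|\pi(x)-x|_1\le K_0|V_n|,\qquad n^{d-2}\sum N_n^2\le K_0\eps^2,\\
n^{d-2}\sum\frac{j_n^2}a\le\frac{\|g\|^2}{\bar a}+\eps,\qquad n^{d-2}\sum_{W_n}\frac{j_n^2}a\le\eps^2,
\end{gather*}
and on which the supremum in Lemma~\ref{l:divcurl}, with $\ell=\lambda\bar a$, is at most $\eps$. The left side of the last displayed inequality has mean $O(|W_n|/n^d)=o(1)$. By Lemmas~\ref{l:R} and \ref{l:divcurl} and Markov's inequality, there is $K_0$, independent of $\eps$, such that $\P(\Omega_n)\ge1/2$ for large $n$.

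\emph{Step 2: if $\eps$ is small and $n$ is large, then $\cC_n(a')\ge\lambda\bar a$ on $\Omega_n$.} Suppose otherwise, and let $u$ be a minimizer for $a'$ with values in $[0,1]$, so that
\begin{equation}\label{e:contra}
n^{2-d}\sum a'(\nabla u)^2<\lambda\bar a .
\end{equation}
Extend $u$ to the cylinder $\Z\times\{0,\dots,n\}^{d-1}$ by $0$ on the left and by $1$ on the right. The new edges have $\nabla u=0$. For every endpoint $x$ of an edge in the support of $b_n$, $\theta_n$ or $g_n$, the set $\cB(x)$ lies in this cylinder. Define a potential $\bar u$ by $\bar u(x)=u(\pi(x))$, except that $\bar u(x)=u(x)$ if $x\in V_n$, if $x$ lies on an electrode, or if $\pi(x)$ lies outside the cylinder. Since $f_n$ is a unit flow,
\begin{equation}\label{e:three}
1=\sum r_n\nabla\bar u+\sum g_n\nabla\bar u+\sum\theta_n\nabla u .
\end{equation}

Let $e\in\supp r_n$ have endpoints $x$ and $y$. We claim that
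\begin{equation}\label{e:path}
|\nabla\bar u(e)|\le\sum_{e'\in(\cB(x)\cup\cB(y))\cap E_n}|\nabla u(e')|\,\one\{a'(e')\ge\eta\}.
\end{equation}
If both endpoints lie on an electrode, the left side is zero. If neither does, follow the open path from $\pi(x)$ to $\pi(y)$, prolonged along $\Gamma_n$ to those of $x,y$ that lie in $V_n$. If only $y$ does, follow the open path from $\pi(x)$ to the half-space bounded by that electrode, on which $u=\bar u(y)$, again prolonged to $x$ if $x\in V_n$. After erasing loops, these paths give \eqref{e:path}.

In the rest of this step, $K$ does not depend on $\eps$. By \eqref{e:path}, \eqref{e:contra} and the Cauchy--Schwarz inequality, the first term of \eqref{e:three} is at most
\[
\sum_{e':\,a'(e')\ge\eta}N_n(e')|\nabla u(e')|\le\big(K_0\eps^2\lambda\bar a/\eta\big)^{1/2}=K\eps .
\]
In the second term, replacing $\bar u$ by $u\circ\pi$ costs $O(|V_n|/n^d)=o(1)$, by summation by parts. Since $a\le a'$, the function $u$ is admissible in Lemma~\ref{l:divcurl}, so the second term is within $\eps+o(1)$ of $\sum j_n\nabla u$. The edges of $W_n$ contribute at most $\eps(\lambda\bar a)^{1/2}$ to this last sum. Therefore, for large $n$,
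\begin{align*}
1&\le K\eps+\sum_{E_n\setminus W_n}j_n\nabla u+\sum_{W_n}\theta_n\nabla u\\
&\le K\eps+\Big(\frac{\|g\|^2}{\bar a}+\eps+\frac{M_n(\theta_n)}w\Big)^{1/2}(\lambda\bar a)^{1/2},
\end{align*}
where we used the Cauchy--Schwarz inequality, \eqref{e:wires} and \eqref{e:contra}. For small $\eps$ and large $n$, this contradicts \eqref{e:w}.

\emph{Step 3: the cost of the modification.} On $\Omega_n$, the restriction of $\pi$ to $V_n$ takes at most
\[
e^{K_0|V_n|}\Big(\sum_{z\in\Z^d}e^{-|z|_1}\Big)^{|V_n|}=e^{o(v_n)}
\]
values. Hence there is a deterministic set $\Gamma$ of $o(v_n)$ edges such that $w^*=\max(w_n,\eta\one_\Gamma)$ satisfies $\P(\cC_n(\max(a,w^*))\ge\lambda\bar a)\ge e^{-o(v_n)}$. This event and $\{a\ge w^*\}$ are both increasing, and their intersection lies in $\{\cC_n(a)\ge\lambda\bar a\}$. Harris' inequality gives
\[
\P(\cC_n\ge\lambda\bar a)\ge e^{-o(v_n)}\prod_{e\in\supp w^*}\P(a(e)\ge w^*(e)).
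\]
For $c'>c$, Assumption~\ref{a:tail} provides $K$ such that $-\log\P(a(e)\ge r)\le c'r^\alpha+K$ for all $r\ge0$. Since $|\supp w^*|=o(v_n)$, it follows from \eqref{e:wires} that the lower limit in the proposition is at least $-c'w^\alpha M(T)$. Let $c'\downarrow c$ and $w\downarrow\bar aM(T)/(\lambda^{-1}-\|\sigma\|^2)$.
\end{proof}

\subsection{Proofs of Lemmas~\ref{l:iso} and \ref{l:dipole}}

\begin{proof}[Proof of Lemma~\ref{l:iso}]
We flatten the linear potential along the strong wires and estimate the set on which it changes by a covering argument, as in the Lipschitz truncation of \cite{AF84}. Write $M=M(T)>0$ and $\Delta=1-\|\sigma\|^2$. Take the flows of Proposition~\ref{p:discrete}, with $n$ so large that $M_n(\theta_n)\le2M$. For $\ell\in(0,1/2]$, let $\eps=(2M/\ell)^{1/\beta}$, and call $e$ \emph{strong} if $|\theta_n(e)|>\eps$. There are at most $\ell n$ strong edges. Let $\varrho$ be the path distance on $\Lambda_n$ in which strong edges have length $0$ and all other edges have length $1$. Define
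\[
u(x)=\frac1n\max\Big\{\min_{y\in\Lambda_n}\big(y_1+2\varrho(x,y)\big),\ n-2\min_{y:\,y_1=n}\varrho(x,y)\Big\}.
\]
The electrodes are at $\varrho$-distance at least $n/2$, so $u$ is a potential. Moreover, $\nabla u=0$ on strong edges and $|\nabla u|\le2/n$ everywhere.

Suppose that $u(x)\ne x_1/n$. Then the first entry of the maximum is smaller than $x_1$, or the second is larger than $x_1$. In both cases there is $y$ with $2\varrho(x,y)<|x_1-y_1|$. Hence some self-avoiding path from $x$, with $m\ge1$ edges, has more than $m/2$ strong edges. These lie in the $\ell^1$ ball of radius $m$ around $x$. By Vitali's lemma, there is a disjoint family of such balls whose threefold dilates cover all such $x$. The radii in this family sum to at most $2\ell n$. So there are at most $K(\ell n)^d$ such $x$, and
\[
n^{2-d}\sum(\nabla u)^2\le1+K_1\ell^d+o(1)
\]
for a constant $K_1=K_1(d)\ge2^d$. Also, $|\sum\theta_n\nabla u|\le2\eps^{1-\beta}M_n(\theta_n)\le2(2M)^{1/\beta}\ell^{1-1/\beta}$. Testing the unit flow with $u$ and letting $n\to\infty$, we obtain
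\[
1\le\tfrac12\|\sigma\|^2+\tfrac12(1+K_1\ell^d)+2(2M)^{1/\beta}\ell^{1-1/\beta}.
\]
Choose $\ell=(\Delta/2K_1)^{1/d}$. Then $2M\ge(\Delta/8)^\beta\ell^{1-\beta}$, that is, $KM\ge\Delta^{(1+\beta(d-1))/d}$. The lemma follows from \eqref{e:exp}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:dipole}]
We use a Cantor measure that is thin enough to be reached by a network of finite energy, and thick enough to be reached by a square integrable field. Let $N=2^d$. The hypothesis is equivalent to $(1-\beta)(d-2)<1$, so there is $\rho\in(0,1/2)$ with
\begin{equation}\label{e:rho}
\rho N^{1-\beta}<1<N\rho^{d-2}.
\end{equation}
Let $\xi_1,\xi_2,\dots$ be uniform on $\{-1,1\}^d$, let $Y$ be uniform on the unit ball, and let all of them be independent. Put $X_k=\sum_{l=1}^k\rho^{l-1}\xi_l$ for $0\le k\le\infty$. For finite $k$, the $N^k$ values of $X_k$ are at mutual distance at least $\rho^k/K$. Define the vector measures
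\[
T^k=\E\seg{X_k}{X_{k+1}},\qquad\sigma^k\,dx=\E\seg{X_k+\rho^kY}{X_{k+1}+\rho^{k+1}Y}.
\]
The network $T^k$ consists of $N^{k+1}$ segments of $\ell^1$ length $d\rho^k$ and weight $N^{-k-1}$. So its mass is at most $d\rho^k$, and $M(T^k)\le K(\rho N^{1-\beta})^k$. The density $\sigma^0$ exists, is bounded and has compact support, because $(1-t+t\rho)Y+tX_1$ has a density bounded uniformly in $t\in[0,1]$. By scaling,
\[
\sigma^k=N^{-k}\rho^{k(1-d)}\sum_z\sigma^0\big((\cdot-z)/\rho^k\big),
\]
where $z$ runs over the values of $X_k$. The supports in this sum have bounded overlap, so $\|\sigma^k\|^2\le K(N\rho^{d-2})^{-k}$.

By \eqref{e:rho}, $T^*=\sum_kT^k$ is a network and $\sigma^*=\sum_k\sigma^k$ belongs to $L^2$. Both have compact support. For $\phi\in C^1(\R^d)$ the sums telescope, and $F^*=T^*-\sigma^*dx$ satisfies
\[
\int\nabla\phi\cdot dF^*=\big(\E\phi(X_\infty)-\phi(0)\big)-\big(\E\phi(X_\infty)-\E\phi(Y)\big)=\E\phi(Y)-\phi(0).
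\]
It follows that
\[
\seg0{\ve_1}+F^*(\cdot-\ve_1)-F^*-\E\seg Y{Y+\ve_1}
\]
is divergence free. The last term has a bounded density. So this measure is the sum of a square integrable field $\sigma^\circ$ and the network $T^\circ=\seg0{\ve_1}+T^*(\cdot-\ve_1)-T^*$, for which $T_1^\circ(\R^d)=1$.
\end{proof}

\appendix

\section{Some facts on percolation and correctors}\label{s:app}

For completeness, we derive the two lemmas of Section~\ref{s:model} that concern the typical environment. The Hilbert space construction of correctors is classical; see \cite{Bi11} for a survey.

\begin{proof}[Proof of Lemma~\ref{l:R}]
Let $K$ be as in Result~\ref{r:perc}, let $t$ be a large integer, and put $y^\pm=\pm\lfloor t/K\rfloor\ve_1$. We have $R(0)\le t$ provided that $|\pi(0)|_1\le t$, that $|\pi(y^\pm)-y^\pm|_1<|y^\pm|_1$, and that $D^*(0,y)\le t$ for $y=y^\pm$ and for all neighbours $y$ of $0$. By Result~\ref{r:perc}, these conditions fail with probability exponentially small in $t$. Consequently, $p_i(x)=\P((x,i)\in\cB(0))^{1/2}$ is summable over $\Z^d$. By Minkowski's inequality and stationarity,
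\[
\Big\|\sum_xG(x)\one\{(y,i)\in\cB(x)\}\Big\|_{L^2(\P)}\le\sum_xG(x)p_i(y-x).
\]
The choice $G\equiv1$ gives the square integrability. Young's convolution inequality gives the last assertion.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:corr}]
Consider the Hilbert space of $\R^d$-valued functions $V$ of the environment, with $\langle V,V\rangle=\E\sum_ia(0,i)V_i^2$. Let $\mathcal G$ be the closure of the set of vectors $(D_i\varphi)_{i\le d}$ with $\varphi$ bounded and local. Let $V^k$ be the projection of the constant $\ve_k$ onto $\mathcal G^\perp$. The squared distance from a constant $\xi$ to $\mathcal G$ is a quadratic form in $\xi$ that is invariant under the symmetries of $\Z^d$. It therefore equals $\bar a|\xi|^2$, which means that $\langle V^k,V^l\rangle=\bar a\delta_{kl}$. Approximating $V^k-\ve_k\in\mathcal G$ by vectors $(D_i\varphi_k)_i$ proves i).

Put $j^k(x,i)=a(x,i)V^k_i(\tau_xa)$. This field is integrable because $\E a(e)<\infty$. Orthogonality to $\mathcal G$ says that its divergence at $0$ is orthogonal to all bounded local functions, which gives the node law. The two expectations in ii) are $\langle V^k,\ve_i\rangle=\langle V^k,V^i\rangle$ and $\langle V^k,V^l\rangle$. On positive edges, $j^k/a$ is an almost sure limit of gradients, and so it is a gradient on each cluster of such edges. On a finite cluster, the node law then gives $\sum(j^k)^2/a=0$. This proves ii).

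Clearly $\bar a\le\E a(e)<\infty$. For positivity, let $\varphi$ be bounded and local, and put $u(x)=x_1+\varphi(\tau_xa)$. The field $u(\pi(x))-x_1$ is stationary and integrable. Summing along an open path in $\cB(0)$, we obtain
\[
1=\E\big[u(\pi(\ve_1))-u(\pi(0))\big]\le\sum_{e}\P(e\in\cB(0))^{1/2}\big(\eta^{-1}\E[a(e)\nabla u(e)^2]\big)^{1/2}.
\]
The right side is at most $K(\E\sum_ia(0,i)(\delta_{i1}+D_i\varphi)^2)^{1/2}$, with $K$ independent of $\varphi$. Hence $\bar a\ge K^{-2}$.
\end{proof}

\end{document}
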